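\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Vin}{V^{\mathrm{in}}}
\newcommand{\Vout}{V^{\mathrm{out}}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{HYPERBOLIC DYNAMICS AND OPERATOR NORM STABILITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact metric space of dimension at most two, and $\alpha$ a homeomorphism of $X$ whose points of any given period form a totally disconnected set. We prove that an asymptotic matrix representation of $C(X)\rtimes_\alpha\Z$ on which the Bott classes of $X$ vanish is close, in operator norm, to a direct sum of weighted cyclic shifts along periodic pseudo-orbits. If $\alpha$ has periodic shadowing, it is therefore close to a true representation of the same dimension. It follows that the Baumslag--Solitar groups $BS(1,m)$ with $|m|\geq 2$, the lamplighter groups with finite abelian lamps, and the fundamental groups of torus bundles with orientation reversing Anosov monodromy are operator norm stable. We also determine exactly which finitely generated groups $N\rtimes\Z$, with $N$ torsion-free abelian of rank at most two, are operator norm stable. The method comes from the classification of minimal crossed products: we find projections in an ambient algebra, move them along orbits, and reconnect the broken orbits by Berg's technique.
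\end{abstract}

\maketitle

\section{Introduction}

A system of matrix equations is stable if every approximate solution lies close to an exact one. When distances are measured in the operator norm, uniformly in the size of the matrices, stability depends on topology, and much of what is known about it comes from $C^*$-algebra theory. Voiculescu found almost commuting unitary matrices that are far from all commuting pairs \cite{Voi}, and Exel and Loring described the integer valued obstruction behind such examples \cite{EL}. Lin showed that there is no obstruction for two self-adjoint matrices \cite{Lin}. It is now known that for two unitaries, and more generally for commutative algebras with two-dimensional spectrum, the $K$-theoretic obstruction is the only one \cite{GL,ELP1,ELP2,ES}.

For the relations of a noncommutative group, positive results are scarce. Eilers, Shulman and S{\o}rensen began a systematic study in \cite{ESS}; their stable examples include the virtually free groups and some plane crystallographic groups. Dadarlat proved, for a large class that contains the amenable groups, that nonzero rational cohomology in a positive even degree rules out stability \cite{Dad}. In the converse direction, Willett showed that for many low-dimensional groups, among them certain Baumslag--Solitar groups and three-manifold groups, vanishing of the known obstructions gives a weak form of stability, in which one may first add a true representation \cite{Wil}.

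Two basic test cases are the solvable Baumslag--Solitar groups
\[
BS(1,m)=\langle a,t\mid tat^{-1}=a^m\rangle,\qquad |m|\geq2,
\]
and the lamplighter group $\Z/2\wr\Z$. They are stable in permutations \cite{BLT,LL} and in the normalized Hilbert--Schmidt norm \cite{LV}. Those results rest on approximating invariant random subgroups or traces, so they permit arbitrary errors on a subspace of small relative dimension. The operator norm permits no such errors, and the cohomological obstruction of \cite{Dad} vanishes for these groups. To our knowledge their operator norm stability has been open, and no finitely generated amenable group of exponential growth has been known to be operator norm stable.

The $C^*$-algebras of these groups are crossed products $C(X)\rtimes_\alpha\Z$. For minimal $\alpha$ there is an established way to approximate such an algebra in norm. One breaks the orbits over a small set, where a long chain of orthogonal projections is available, and then repairs the break by a slow rotation along the chain. The rotation is due to Berg \cite{Berg}; it was brought to crossed products by Putnam \cite{Put} and Loring \cite{Lor}, and used by Lin and Phillips in \cite{LP}. Strung and Winter \cite{SW} observed that neither $C(X)$ nor the crossed product has to contain the projections. They can be found in a larger algebra, in that case the tensor product with a UHF algebra.

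In this paper we take the larger algebra to be a quotient $\prod M_{k_n}/\bigoplus M_{k_n}$, and we drop minimality. Our main result, Theorem~\ref{main}, is a normal form. Suppose that $\dim X\leq2$ and that the points of each period form a totally disconnected set. If an asymptotic representation of $C(X)\rtimes_\alpha\Z$ annihilates the rank zero classes in $K_0(C(X))$, then after a small perturbation $C(X)$ acts diagonally and the generator of $\Z$ permutes the basis up to scalars. The cycles of the permutation are periodic pseudo-orbits of $\alpha$. These are the models that Pimsner used to construct AF embeddings \cite{Pim}, and the theorem says that there are no others. If $\alpha$ is hyperbolic, the pseudo-orbits are shadowed by periodic orbits, and we arrive at a true representation.

As an application, $BS(1,m)$ is operator norm stable for $|m|\geq 2$. In elementary terms, for every $\epsilon>0$ there is a $\delta>0$ such that any two unitary matrices with $\|uvu^*-v^m\|<\delta$ lie within $\epsilon$ of unitary matrices of the same size that satisfy $uvu^*=v^m$. We also obtain stability of $F\wr\Z$ for every finite abelian group $F$, and we show that $\Z^2\rtimes_A\Z$ is stable precisely when $A$ has determinant $-1$ and nonzero trace. The last statement is part of a complete answer for finitely generated groups $N\rtimes\Z$ with $N$ torsion-free abelian of rank at most two.

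Section~\ref{Preliminaries} contains the definitions and the lifting theorem that we quote. Section~\ref{Strategy} describes the plan of the proof, which is carried out in Section~\ref{Main}. In Section~\ref{Groups} we turn to groups, give examples, and indicate the limits of the method.

\section{Preliminaries}\label{Preliminaries}

Given a sequence $(k_n)$ of nonnegative integers, put
\[
\cQ=\prod_n M_{k_n}\Big/\bigoplus_n M_{k_n}.
\]

\begin{definition}
Let $A$ be a separable unital $C^*$-algebra. A unital $*$-homomorphism $\varphi:A\to\cQ$ is \emph{liftable} if there are unital $*$-homomorphisms $\varphi_n:A\to M_{k_n}$, defined for all large $n$, such that $(\varphi_n(a))$ represents $\varphi(a)$ for every $a\in A$. The algebra $A$ is \emph{matricially stable} if every such $\varphi$, for every sequence $(k_n)$, is liftable. A countable group $G$ is \emph{operator norm stable} if $C^*(G)$ is matricially stable.
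\end{definition}

An \emph{asymptotic representation} of $G$ is a sequence of maps $\varphi_n:G\to U(k_n)$ with $\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|\to0$ for all $g,h\in G$. Stability says that there are then representations $\pi_n:G\to U(k_n)$ with $\|\pi_n(g)-\varphi_n(g)\|\to0$ for all $g$.

We use some standard facts about $\cQ$. Unitaries lift to unitaries, and finite families of projections with sum $1$ lift to such families. A corner $e\cQ e$ is again of the same form as $\cQ$. Taking ranks embeds $K_0(\cQ)$ in $\prod\Z/\bigoplus\Z$. Hence $K_0(\cQ)$ is torsion-free, and $K_0(e\cQ e)\to K_0(\cQ)$ is injective. Finally, by a diagonal argument, it is enough to construct lifts that are correct up to a given $\epsilon>0$ on a given finite set.

For a compact metric space $X$, let $\Inf(X)$ be the kernel of the rank map $K_0(C(X))\to C(X,\Z)$. It is zero when $\dim X\leq1$. The group $\Inf(\T^2)\cong\Z$ is generated by the Bott element, whose image under a pair of almost commuting unitary matrices is called their \emph{Bott index} \cite{EL}. A finite dimensional representation of $C(X)$ is a sum of point evaluations, so it annihilates $\Inf(X)$. The following converse, which rests on Lin's theorem, is due to Gong and Lin \cite{GL} and to Eilers, Loring and Pedersen \cite{ELP1,ELP2}; see also \cite{ES}.

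\begin{theorem}\label{lift}
Let $X$ be a compact metric space with $\dim X\leq2$. A unital $*$-homomorphism $\psi:C(X)\to\cQ$ is liftable if and only if $\psi_*(\Inf(X))=0$.
\end{theorem}

It is enough to know this for finite polyhedra. Indeed, write $X$ as an inverse limit of polyhedra $X_i$ of dimension at most two, and lift the map induced by $\psi$ on $C(X_i)$. As $n\to\infty$, the evaluation points of the lift approach the image of $X$ in $X_i$. Move them into that image, choose preimages in $X$, and apply the diagonal argument. For our results on groups, the $X_i$ can be taken to be finite disjoint unions of tori of dimension at most two.

Let $\alpha$ be a homeomorphism of $X$, and let $u\in C(X)\rtimes_\alpha\Z$ be the canonical unitary, so that $ufu^*=f\circ\alpha^{-1}$. A \emph{$\delta$-cycle} is a family $(x_i)_{i\in\Z/l}$ with $d(\alpha x_i,x_{i+1})\leq\delta$ for all $i$. We say that $\alpha$ has \emph{periodic shadowing} if for every $\epsilon>0$ there is a $\delta>0$ such that, for each $\delta$-cycle $(x_i)_{i\in\Z/l}$, there is a $0$-cycle $(y_i)_{i\in\Z/l}$ with $d(x_i,y_i)<\epsilon$ for all $i$.

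A \emph{monomial pair} in $M_k$ is a pair $(\pi,v)$ given by
\begin{equation}\label{monomial}
\pi(f)\xi_i=f(x_i)\xi_i\quad(f\in C(X)),\qquad v\xi_i=\lambda_i\xi_{s(i)},
\end{equation}
where $\xi_1,\dots,\xi_k$ is an orthonormal basis, $x_i\in X$, $|\lambda_i|=1$, and $s$ is a permutation. Its \emph{defect} is $\max_i d(\alpha x_i,x_{s(i)})$. A monomial pair of defect zero is a covariant representation.

\section{Strategy}\label{Strategy}

Let $\varphi:C(X)\rtimes_\alpha\Z\to\cQ$ be given, and put $U=\varphi(u)$. The first task is to replace $X$ by a symbolic system. When $X$ is connected, $C(X)$ has no projections to work with. Lemma~4.1 of \cite{SW} meets the same difficulty by finding a projection, supported near one point, in the ambient algebra, and its translates are then used in place of characteristic functions. We do this along the whole boundary $B$ of a fine partition of $X$, and obtain projections $p_a\in\cQ$ that represent the cells.

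We need the $p_a$ to commute with their translates under $U$. This can only fail where $B$ meets a translate of itself. In Lemma~\ref{position} we arrange that each orbit visits $B$ at most twice, so that the crossings come in disjoint pairs. In Lemma~\ref{commute} we choose the projections near one crossing of each pair and transport the choice to the other. Theorem~\ref{lift} allows us to fill in the rest.

The second task is to put $U$ into monomial form. We break the orbits of the symbolic system at a sparse set of markers. Between markers, $U$ carries an orthonormal basis up a tower. At the markers, Berg's technique lets us insert any unitary that respects the next $L$ symbols, at a cost of $\pi/L$. Equality of ranks plays the role that equality of $K_0$-classes has in Lemma~4.4 of \cite{SW}.

The obstacle not present in the minimal case is that an orbit may stay near a short periodic orbit for an unbounded time, during which no markers can be placed. Lemma~\ref{markers} puts one marker at the entrance of each such stay and one at its exit, both followed by the same $L$ symbols. The subspaces at the entrances and exits have equal dimension. In Lemma~\ref{berg} we feed the exits back into the entrances, which splits off the periodic part as a direct summand.

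\section{Main Results}\label{Main}

The general position argument in the first lemma is of a kind familiar from the work of Kulesza \cite{Kul} and Lindenstrauss \cite{Lind}.

\begin{lemma}\label{position}
Let $X$ be a compact metric space with $\dim X\leq2$, and let $\alpha$ be a homeomorphism such that $\Fix(\alpha^q)$ is totally disconnected for all $q\geq1$. For every $\eta>0$ there are a finite partition $(E_a)_{a\in\cA}$ of $X$ into nonempty sets of diameter less than $\eta$, and a closed set $B\subset X$, such that
\begin{enumerate}
\item[\textup{(i)}] each $1_{E_a}$ is continuous at every point of $X\setminus B$,
\item[\textup{(ii)}] for each $x\in X$ there are at most two integers $k$ with $\alpha^kx\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $f=(f_1,\dots,f_m)\in C(X,\R^m)$ such that the sets $\{f_i>0\}$ cover $X$ and each $\{f_i\geq0\}$ has diameter less than $\eta$. It is open, and it is nonempty for suitable $m$. Recall that if $K$ is compact metric and $\dim K<d$, then the maps that omit $0$ are open and dense in $C(K,\R^d)$.

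Consider the following conditions on $f$.
\begin{enumerate}
\item[(a)] The function $f_i$ has no zero on $\Fix(\alpha^q)$.
\item[(b)] The map $(f_{i_1},f_{i_2}\circ\alpha^j,f_{i_3}\circ\alpha^k)$ omits $0$ on $K$. Here $0<j<k$, and $K$ is the closure of a member of a fixed countable base such that $K$, $\alpha^jK$ and $\alpha^kK$ are pairwise disjoint.
\end{enumerate}
As the indices and $K$ vary, these are countably many open conditions. Each is dense, by the fact just recalled and Tietze's theorem. In (b), disjointness ensures that the three coordinates can be perturbed independently, even if some of $i_1,i_2,i_3$ coincide. By Baire's theorem, some $f\in\Omega$ satisfies all the conditions.

Put $B=\bigcup_if_i^{-1}(0)$, and let the $E_a$ be the nonempty sets among
\[
\{f_i>0\}\setminus\bigcup_{i'<i}\{f_{i'}>0\},\qquad 1\leq i\leq m.
\]
Then (i) holds. Suppose that $x,\alpha^jx,\alpha^kx\in B$ with $0<j<k$. By (a), $x$ is not periodic. So it lies in a set $K$ as in (b), which is a contradiction.
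\end{proof}

\begin{lemma}\label{commute}
Let $X$, $\alpha$, $(E_a)$ and $B$ be as in Lemma~\ref{position}. Let $\varphi:C(X)\rtimes_\alpha\Z\to\cQ$ be a unital $*$-homomorphism, put $\psi=\varphi|_{C(X)}$ and $U=\varphi(u)$, and suppose that $\psi_*(\Inf(X))=0$. Then for every $W\geq1$ there is a unital $*$-homomorphism $\Theta:\ell^\infty(X)\to\cQ$ extending $\psi$ such that the projections $p_a=\Theta(1_{E_a})$ satisfy
\[
[p_a,U^{-k}p_bU^k]=0\qquad(a,b\in\cA,\ 1\leq k\leq W).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{lift}, $\psi$ lifts to sums of point evaluations. These are defined on all bounded functions, so they give an extension $\psi_0:\ell^\infty(X)\to\cQ$ of $\psi$. For $k\geq1$, the formula
\[
\psi_k(g)=U^k\psi_0(g\circ\alpha^k)U^{-k}
\]
defines another extension of $\psi$.

Put $Z_k=B\cap\alpha^{-k}B$. By Lemma~\ref{position}(ii), the $2W$ compact sets $Z_k$ and $\alpha^kZ_k$, $1\leq k\leq W$, are pairwise disjoint. Choose open sets $O_k\supset Z_k$ such that the sets $O_k$ and $\alpha^kO_k$ have pairwise disjoint closures, and put
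\[
e_k=\psi_0(1_{O_k}),\qquad e_k'=\psi_k(1_{\alpha^kO_k}).
\]
These projections commute with $\psi(C(X))$. They are mutually orthogonal: there are continuous functions with pairwise disjoint supports that equal $1$ on the respective sets, and their images under $\psi$ act as units on the respective projections. Let $e=1-\sum_k(e_k+e_k')$.

The maps $f\mapsto\psi(f)e_k$ and $f\mapsto\psi(f)e_k'$ are represented by sums of point evaluations, so they annihilate $\Inf(X)$. Since $\psi$ annihilates $\Inf(X)$, so does $f\mapsto\psi(f)e$. By Theorem~\ref{lift}, applied in $e\cQ e$, this map extends to a unital $*$-homomorphism $\chi:\ell^\infty(X)\to e\cQ e$. Define
\[
\Theta(g)=\chi(g)+\sum_{k=1}^W\psi_0(g1_{O_k})+\sum_{k=1}^W\psi_k(g1_{\alpha^kO_k}).
\]
The summands have orthogonal ranges, so $\Theta$ is a unital $*$-homomorphism, and it extends $\psi$. For $g\in\ell^\infty(X)$ we have
\begin{equation}\label{local}
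\Theta(g)\psi(h)=
\begin{cases}
\psi_0(gh)&\text{if }h\in C_0(O_k),\\
\psi_k(gh)&\text{if }h\in C_0(\alpha^kO_k),
\end{cases}
\end{equation}
because $\psi(h)=e_k\psi(h)$ in the first case and $\psi(h)=e_k'\psi(h)$ in the second.

Fix $a$, $b$ and $k$, and put $p=p_a$ and $p'=U^{-k}p_bU^k$. Both commute with $\psi(C(X))$, and for $h\in C(X)$,
\begin{equation}\label{pprime}
p'\psi(h)=U^{-k}\,\Theta(1_{E_b})\psi(h\circ\alpha^{-k})\,U^k.
\end{equation}
Choose a partition of unity $h_1,h_2,h_3$ subordinate to the open cover of $X$ by $X\setminus B$, $X\setminus\alpha^{-k}B$ and $O_k$. The function $1_{E_a}h_1$ is continuous. Hence $p\psi(h_1)\in\psi(C(X))$, and $[p,p']\psi(h_1)=0$. In the same way, \eqref{pprime} gives $p'\psi(h_2)\in\psi(C(X))$, and $[p,p']\psi(h_2)=0$. Finally, let $h=h_3^{1/2}$. By \eqref{local} and \eqref{pprime},
\[
p\psi(h)=\psi_0(1_{E_a}h),\qquad p'\psi(h)=\psi_0\bigl((1_{E_b}\circ\alpha^k)h\bigr).
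\]
These elements commute, so $[p,p']\psi(h_3)=0$. Adding the three identities gives $[p,p']=0$.
\end{proof}

We now pass to the full shift $\Sigma=\cA^\Z$ over a finite alphabet, with $(\sigma x)_i=x_{i+1}$. The next lemma refines Krieger's marker lemma \cite{Kri} by prescribing the markers at the two ends of a periodic stretch.

\begin{lemma}\label{markers}
Let $L\geq1$, and let $y_1,\dots,y_J$ represent the periodic orbits of $\sigma$ of length at most $L$. Write $q_j$ for the least period of $y_j$. There are clopen sets $V_1,\dots,V_J,Y^0\subset\Sigma$ and an integer $M$ with the following properties. Put
\begin{gather*}
\Vin_j=V_j\setminus\sigma^{q_j}V_j,\qquad \Vout_j=\sigma^{q_j}V_j\setminus V_j,\qquad T=\bigcup_j\bigcup_{0\leq t<q_j}\sigma^tV_j,\\
Y^+=Y^0\cup\bigcup_j\Vin_j,\qquad Y^-=Y^0\cup\bigcup_j\Vout_j,\qquad Y=Y^+\cup Y^-.
\end{gather*}
\begin{enumerate}
\item[\textup{(i)}] Every point of $V_j\cup\sigma^{q_j}V_j$ agrees with $y_j$ in the coordinates $0,\dots,L$.
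\item[\textup{(ii)}] The sets $\sigma^tV_j$ $(0\leq t<q_j)$, the sets $\Vout_j$, and $Y^0$ are pairwise disjoint.
\item[\textup{(iii)}] The sets $Y,\sigma Y,\dots,\sigma^LY$ are pairwise disjoint.
\item[\textup{(iv)}] For $y\in Y^-$, the number $\tau(y)=\min\{t\geq1\mid\sigma^ty\in Y^+\}$ is at most $M$, and $\sigma^ty\notin Y$ for $0<t<\tau(y)$. The map $(y,t)\mapsto\sigma^ty$ is a bijection from $\{(y,t)\mid y\in Y^-,\ 0\leq t<\tau(y)\}$ onto $\Sigma\setminus T$, and $y\mapsto\sigma^{\tau(y)}y$ is a bijection from $Y^-$ onto $Y^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=2\cdot L!$, so that $R>L$ and every $q_j$ divides $R$. Let $C_j$ be the set of points that agree with $y_j$ in the coordinates $[-R-L,R+L]$, and put
\[
V_j=\bigcup_{i=1}^{R/q_j}\sigma^{-iq_j}C_j.
\]
Then (i) holds.

Fix $x\in\Sigma$. Call $n\in\Z$ an \emph{$E$-time} if $\sigma^nx\in E$, and a \emph{site} if it is a $C_j$-time for some $j$. Suppose that $n$ is a $C_j$-time, $n'$ is a $C_{j'}$-time, and $0\leq n'-n\leq R+L$. The $R$-periodic sequences $\sigma^{-n}y_j$ and $\sigma^{-n'}y_{j'}$ both agree with $x$ on an interval of more than $R$ coordinates, so they are equal. Hence $j=j'$, the period $q_j$ divides $n'-n$, and all of $n,n+q_j,\dots,n'$ are $C_j$-times.

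The sites therefore fall into \emph{runs}. A run is a maximal progression of $C_j$-times with difference $q_j$, and distinct runs are more than $R+L$ apart. Consider a run with first element $n_-$ and last element $n_+$, allowing $n_-=-\infty$ and $n_+=\infty$. The $V_j$-times that it contributes are $n_--R,n_--R+q_j,\dots,n_+-q_j$. So it contributes the interval $[n_--R,n_+)$ of $T$-times, the $\Vin_j$-time $n_--R$ if $n_-$ is finite, and the $\Vout_j$-time $n_+$ if $n_+$ is finite. The intervals $[n_--R,n_+]$ have length at least $R>L$, and those of distinct runs are more than $L$ apart.

Let $K$ be the clopen set of points that have no site in $[-R-L,R+L]$. It contains no point of period at most $L$. So it is a finite union of clopen sets $K_i$ with $K_i\cap\sigma^tK_i=\emptyset$ for $1\leq t\leq L$. Define recursively
\[
K_i'=K_i\setminus\bigcup_{i'<i}\ \bigcup_{|t|\leq L}\sigma^tK_{i'}',\qquad Y^0=\bigcup_iK_i'.
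\]
Distinct $Y^0$-times are more than $L$ apart, and every $K$-time is within $L$ of a $Y^0$-time. Since $Y^0\subset K$, every $Y^0$-time is more than $L$ away from each interval $[n_--R,n_+]$. This proves (ii) and (iii).

Put $M=2R+2L+2$ and $n_0=R+L+2$. If $n_0$ is a $K$-time, there is a $Y^0$-time within $L$ of it. Otherwise there is a site $n$ within $R+L$ of $n_0$, and then $n-1$ is a $T$-time. In both cases $[1,M]$ contains a $(Y^0\cup T)$-time. As $x$ is arbitrary, so does every interval of $M$ consecutive integers.

Now consider a maximal interval of times that are not $T$-times. If it has a first element, that is a $\Vout_j$-time for some $j$. If it has a last element, the next time is a $\Vin_j$-time for some $j$. The $Y^0$-times thus divide it into blocks $[n,n')$ with $n'-n\leq M$, where $n$ is a $Y^-$-time, $n'$ is a $Y^+$-time, and no $Y$-time lies between them. Every $Y^-$-time begins exactly one block, and every $Y^+$-time immediately follows exactly one. This is (iv).
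\end{proof}

Write $[a]_i=\{x\in\Sigma\mid x_i=a\}$, and let $\mathcal{C}_r\subset C(\Sigma)$ be the algebra of functions that depend only on the coordinates in $[-r,r]$. An \emph{$r$-model} in $M_k$ consists of a unital $*$-homomorphism $\rho:\mathcal{C}_r\to M_k$ and a unitary $v\in M_k$ such that
\[
v\rho(1_{[a]_i})v^*=\rho(1_{[a]_{i-1}})\qquad(a\in\cA,\ -r<i\leq r).
\]
If $E$ depends only on the coordinates in $[-r',r']$ and $|t|\leq r-r'$, it follows that
\begin{equation}\label{cov}
v^t\rho(1_E)v^{-t}=\rho(1_{\sigma^tE}).
\end{equation}

\begin{lemma}\label{berg}
For every finite alphabet $\cA$ and every $L\geq1$ there is an $r$ with the following property. Let $(\rho,v)$ be an $r$-model in $M_k$, and put $p_a=\rho(1_{[a]_0})$. Then there are a unitary $v'$ with $\|v'-v\|\leq\pi/L$ and an orthonormal basis of $\C^k$ such that every $p_a$ is diagonal and $v'$ permutes the basis up to scalars.
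\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{markers}. Partition $Y^-$ into finitely many clopen sets $D$, on each of which $\tau$ and the coordinates $0,\dots,M+L$ are constant. For a word $c=c_0\cdots c_L$, let $[c]$ be the set of points that read $c$ in the coordinates $0,\dots,L$. Only finitely many clopen sets $E$ and exponents $t$ occur below, and they depend only on $\cA$ and $L$. Choose $r$ so large that \eqref{cov} applies to all of them. Write $H(E)$ for the range of $\rho(1_E)$.

We first construct a unitary $w$ such that $wv$ has the required form. The unitary $v^{q_j}$ maps $H(V_j)$ onto $H(\sigma^{q_j}V_j)$. Subtracting the dimension of $H(V_j\cap\sigma^{q_j}V_j)$ gives
\begin{equation}\label{flux}
\dim H(\Vin_j)=\dim H(\Vout_j).
\end{equation}
By Lemma~\ref{markers}(i), $\Vin_j$ and $\Vout_j$ lie in a common cylinder $[c]$. Consequently
\begin{equation}\label{balance}
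\dim H(Y^+\cap[c])=\dim H(Y^-\cap[c])\qquad\text{for every }c.
\end{equation}

Choose an orthonormal basis of each $H(D)$, and let $\Xi$ be the union of these bases. For $\xi\in\Xi\cap H(D)$, let $\tau(\xi)$ be the value of $\tau$ on $D$. By Lemma~\ref{markers}(iv), the vectors
\begin{equation}\label{towers}
v^t\xi\qquad(\xi\in\Xi,\ 0\leq t<\tau(\xi))
\end{equation}
form an orthonormal basis of $H(\Sigma\setminus T)$, and each lies in the range of some $p_a$. Likewise, the vectors $v^{\tau(\xi)}\xi$ form an orthonormal basis $\Xi^+$ of $H(Y^+)$. Every vector in $\Xi\cup\Xi^+$ lies in some $H([c])$. By \eqref{balance} there is a bijection $\Xi^+\to\Xi$ that preserves the word $c$.

Let $w$ act on $H(Y^+)$ by this bijection. Using \eqref{flux}, let it map each $H(\Vout_j)$ isometrically onto $H(\Vin_j)$. Let it be the identity on $H(Y)^\perp$. Since
\[
H(Y)=H(Y^+)\oplus\bigoplus_jH(\Vout_j)=H(Y^-)\oplus\bigoplus_jH(\Vin_j),
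\]
the operator $w$ is unitary. It leaves each $H(Y\cap[c])$ invariant.

The unitary $wv$ permutes the vectors \eqref{towers}. Indeed, it agrees with $v$ below the top of each tower, and it sends the top vectors onto $\Xi$. To find its action on $H(T)$, note that $Y\cap T=\bigcup_j\Vin_j$. So $wv$ maps $H(\sigma^tV_j)$ onto $H(\sigma^{t+1}V_j)$ when $t+1<q_j$, and it maps $H(\sigma^{q_j-1}V_j)$ onto
\[
w\bigl(H(V_j\cap\sigma^{q_j}V_j)\oplus H(\Vout_j)\bigr)=H(V_j\cap\sigma^{q_j}V_j)\oplus H(\Vin_j)=H(V_j).
\]
Choose an orthonormal eigenbasis for $(wv)^{q_j}$ on $H(V_j)$, and take its images under $(wv)^t$ for $0\leq t<q_j$. Each of these vectors lies in the range of some $p_a$, by Lemma~\ref{markers}(i). Together with \eqref{towers} they form an orthonormal basis $\mathcal{B}$ of $\C^k$, in which the $p_a$ are diagonal and which $wv$ permutes up to scalars.

We now apply Berg's technique to spread $w$ along the orbit. Write $w=\exp(ih)$, where $h$ is self-adjoint, has norm at most $\pi$, vanishes on $H(Y)^\perp$, and leaves each $H(Y\cap[c])$ invariant. Put $h_t=v^thv^{-t}$ for $0\leq t\leq L$. By Lemma~\ref{markers}(iii), these operators have mutually orthogonal supports. Each $h_t$ is a sum of operators supported on the subspaces $H(\sigma^t(Y\cap[c]))$, and such a subspace lies in the range of $p_{c_t}$. Thus $h_t$ commutes with every $p_a$, and so does
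\[
z=\exp\Bigl(i\sum_{t=0}^{L-1}\Bigl(1-\frac tL\Bigr)h_t\Bigr).
\]
Since conjugation by $v$ takes $h_t$ to $h_{t+1}$, we have
\[
zvz^*=z(vz^*v^*)v=\exp\Bigl(-\frac iL\sum_{t=1}^Lh_t\Bigr)wv.
\]
Hence $\|zvz^*-wv\|\leq\pi/L$. The unitary $v'=z^*wvz$ and the basis $z^*\mathcal{B}$ have the required properties.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a compact metric space with $\dim X\leq2$, and let $\alpha$ be a homeomorphism such that $\Fix(\alpha^q)$ is totally disconnected for all $q\geq1$. Let $\varphi:C(X)\rtimes_\alpha\Z\to\cQ$ be a unital $*$-homomorphism whose restriction to $C(X)$ annihilates $\Inf(X)$.
\begin{enumerate}
\item[\textup{(i)}] There are monomial pairs $(\pi_n,v_n)$ in $M_{k_n}$, with defects tending to zero, such that $(v_n)$ represents $\varphi(u)$ and $(\pi_n(f))$ represents $\varphi(f)$ for every $f\in C(X)$.
\item[\textup{(ii)}] If $\alpha$ has periodic shadowing, then $\varphi$ is liftable.
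\end{enumerate}
\end{theorem}

\begin{proof}
Put $U=\varphi(u)$. Let $\mathcal{F}\subset C(X)$ be finite and let $\epsilon>0$. Apply Lemma~\ref{position} with $\eta$ so small that each $f\in\mathcal{F}$ varies by less than $\epsilon$ on each $E_a$, and pick points $x_a\in E_a$. Choose $L>\pi/\epsilon$, and take $r$ from Lemma~\ref{berg} for $\cA$ and $L$. Let $\Theta$ and $p_a$ be given by Lemma~\ref{commute} with $W=2r$. Since $\Theta$ is contractive,
\begin{equation}\label{step}
\Bigl\|\varphi(f)-\sum_af(x_a)p_a\Bigr\|\leq\epsilon\qquad(f\in\mathcal{F}).
\end{equation}

The projections $U^{-i}p_aU^i$ with $|i|\leq r$ commute. So there is a unital $*$-homomorphism $\rho:\mathcal{C}_r\to\cQ$ with $\rho(1_{[a]_i})=U^{-i}p_aU^i$. Lift it to unital $*$-homomorphisms $\rho_n$, and lift $U$ to unitaries $U_n$. On the finite dimensional algebra of functions of the coordinates in $(-r,r]$, the distance between the $*$-homomorphisms
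\[
g\mapsto U_n\rho_n(g)U_n^*\qquad\text{and}\qquad g\mapsto\rho_n(g\circ\sigma^{-1})
\]
tends to zero. For large $n$ they are therefore conjugate by unitaries that tend to $1$. After correcting $U_n$ by these unitaries, we may assume that $(\rho_n,U_n)$ is an $r$-model for large $n$.

Lemma~\ref{berg} gives unitaries $v_n$ with $\|v_n-U_n\|<\epsilon$ that form monomial pairs with
\[
\pi_n(f)=\sum_af(x_a)\rho_n(1_{[a]_0}).
\]
By \eqref{step}, these pairs represent $\varphi$ up to $\epsilon$ on $\mathcal{F}\cup\{u\}$. The diagonal argument now yields monomial pairs, again denoted by $(\pi_n,v_n)$, that represent $\varphi$ exactly on $C(X)$ and on $u$.

Write them in the form \eqref{monomial}, suppressing $n$ in the data. For every $f\in C(X)$,
\[
\max_i|f(\alpha x_i)-f(x_{s(i)})|=\|v_n\pi_n(f\circ\alpha)v_n^*-\pi_n(f)\|\longrightarrow0.
\]
By compactness of $X$, the defects $\delta_n$ tend to zero. This proves (i).

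Along each cycle of $s$, the points $x_i$ form a $\delta_n$-cycle. If $\alpha$ has periodic shadowing, then for large $n$ there are points $y_i$ with $\alpha y_i=y_{s(i)}$, such that $\max_id(x_i,y_i)\to0$. Put $\pi_n'(f)\xi_i=f(y_i)\xi_i$. Then $(\pi_n',v_n)$ is a covariant representation, and $\|\pi_n'(f)-\pi_n(f)\|\to0$ for every $f\in C(X)$. The corresponding representations of $C(X)\rtimes_\alpha\Z$ lift $\varphi$.
\end{proof}

\section{Stability of groups. Outlook.}\label{Groups}

Let $N$ be an abelian group with an automorphism $\theta$, and let $G=N\rtimes_\theta\Z$. Then $G$ is finitely generated if and only if $N$ is finitely generated as a module over $\Z[\theta,\theta^{-1}]$. We have $C^*(G)=C(X)\rtimes_\alpha\Z$, where $X=\mathrm{Hom}(N,\R/\Z)$ and $\alpha x=x\circ\theta^{-1}$. If $N$ has rank $d=\dim_\Q(N\otimes\Q)<\infty$, then $X$ is an inverse limit of finite disjoint unions of tori of dimension at most $d$, so $\dim X\leq d$. Eigenvalues and the determinant of $\theta$ refer to its action on $N\otimes\C$. We call $\theta$ \emph{hyperbolic} if $d<\infty$ and no eigenvalue has modulus one; this includes the case $d=0$.

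Shadowing for such algebraic systems is well known; see \cite{Mey} for results of this type. We include a proof of the form that we need.

\begin{lemma}\label{shadow}
If $G$ is finitely generated and $\theta$ is hyperbolic, then every $\Fix(\alpha^q)$, $q\geq1$, is finite, and $\alpha$ has periodic shadowing.
\end{lemma}

\begin{proof}
The group $\Fix(\alpha^q)$ is dual to $N/(\theta^q-1)N$. The latter is a finitely generated abelian group of rank zero, so it is finite.

Let $a_1,\dots,a_m$ generate the module $N$. Some nonzero integer multiple $P$ of the characteristic polynomial of $\theta$ has integer coefficients and annihilates every $a_j$. Since $P$ has no zero on the unit circle, $1/P$ has an absolutely convergent Fourier series. If $S$ denotes the shift $(Sz)(i)=z(i-1)$, it follows that $P(S)$ is invertible on $\ell^\infty(\Z/l,\R)$, with a bound on the inverse that does not depend on $l$.

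Take a sequence of $\delta_n$-cycles $(x_i)_{i\in\Z/l_n}$ with $\delta_n\to0$. It suffices to find, for large $n$, $0$-cycles whose uniform distance from them tends to zero. All limits below are uniform in $i$, as $n\to\infty$. For $a\in N$ define $z_a:\Z/l_n\to\R/\Z$ by $z_a(i)=x_i(a)$. Then $z_a$ is additive in $a$, and $z_{\theta a}-Sz_a\to0$. Hence
\[
z_{F(\theta)a}-F(S)z_a\to0
\]
for every Laurent polynomial $F$ with integer coefficients. In particular, $P(S)z_{a_j}$ is the reduction of a real function $e_j$ with $e_j\to0$. Put $z_j'=z_{a_j}-P(S)^{-1}e_j$ modulo $\Z$. Then $P(S)z_j'=0$ and $z_j'-z_{a_j}\to0$.

Suppose that $\sum_jF_j(\theta)a_j=0$ is a relation in $N$. The function $w=\sum_jF_j(S)z_j'$ satisfies $w\to0$ and $P(S)w=0$. Lift it to a real function $\tilde w\to0$. Then $P(S)\tilde w$ is integer valued and tends to zero, so it vanishes for large $n$, and hence $\tilde w=0$. The ring of integer Laurent polynomials is Noetherian, so finitely many relations suffice to present $N$. Thus, for large $n$, the assignment $a_j\mapsto z_j'$ extends to an additive map $a\mapsto z_a'$ with $z_{\theta a}'=Sz_a'$. Moreover $z_a'-z_a\to0$ for each $a\in N$. The characters $y_i(a)=z_a'(i)$ form the required $0$-cycles.
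\end{proof}

\begin{corollary}\label{hyperbolic}
Let $G=N\rtimes_\theta\Z$ be finitely generated, with $N$ abelian and $\theta$ hyperbolic.
\begin{enumerate}
\item[\textup{(i)}] If $N$ has rank at most one, then $G$ is operator norm stable.
\item[\textup{(ii)}] Suppose that $N$ is torsion-free of rank two, and let $a,b\in N$ be linearly independent. An asymptotic representation $(\varphi_n)$ of $G$ is asymptotic to a sequence of representations if and only if the Bott index of $\varphi_n(a)$ and $\varphi_n(b)$ vanishes for large $n$. If $\det\theta\neq1$, this always holds, so $G$ is operator norm stable.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\varphi:C^*(G)\to\cQ$ be a unital $*$-homomorphism, with restriction $\psi$ to $C(X)$. By Lemma~\ref{shadow} and Theorem~\ref{main}, it is liftable if $\psi_*(\Inf(X))=0$. The converse is clear. In case (i), we have $\Inf(X)=0$.

In case (ii), $N$ is an increasing union of copies of $\Z^2$. Continuity of $K$-theory gives a natural isomorphism $\Inf(X)\cong\Lambda^2N$, under which $a\wedge b$ is the Bott element of the pair $a,b$. The group $\Lambda^2N$ is torsion-free of rank one, and $K_0(\cQ)$ is torsion-free. So $\psi_*$ vanishes on $\Inf(X)$ exactly when $\psi_*(a\wedge b)=0$, which is the stated condition.

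Conjugation by $\varphi(u)$ acts trivially on $K_0(\cQ)$, so $\psi_*(\theta a\wedge\theta b)=\psi_*(a\wedge b)$. If $\det\theta=p/q$ with $p,q\in\Z$, then $q(\theta a\wedge\theta b)=p(a\wedge b)$. Hence $(p-q)\psi_*(a\wedge b)=0$, and the last assertion follows.
\end{proof}

Part (i) covers $BS(1,m)=\Z[1/m]\rtimes_m\Z$ for $|m|\geq2$, and more generally $\Z[1/pq]\rtimes_{p/q}\Z$ for coprime nonzero integers $p,q$ with $|p|\neq|q|$. The $\epsilon$--$\delta$ statement in the introduction follows, since a sequence of counterexamples to it would define a homomorphism $C^*(BS(1,m))\to\cQ$ that is not liftable. Part (i) also covers $F\wr\Z$ for every finite abelian group $F$, where $N$ has rank zero. For nontrivial $F$ these groups are not finitely presented.

For torsion-free $N$ of rank at most two, we can remove the hyperbolicity assumption and give a complete list.

\begin{corollary}\label{classification}
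Let $G=N\rtimes_\theta\Z$ be finitely generated, where $N$ is torsion-free abelian of rank $d\leq2$. Then $G$ is operator norm stable if and only if one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] $d=0$;
\item[\textup{(ii)}] $d=1$ and $\theta\neq1$;
\item[\textup{(iii)}] $d=2$, $\det\theta\neq1$, and neither $1$ nor $-1$ is an eigenvalue of $\theta$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $d=1$ and $\theta=-1$, then $N\cong\Z$ and $G$ is the Klein bottle group, which is known to be stable \cite{ELP1,ESS}. In all other cases listed, $\theta$ is hyperbolic. For (iii), note that a nonreal eigenvalue of modulus one would force $\det\theta=1$. So Corollary~\ref{hyperbolic} applies.

For the converse we use the theorem of Dadarlat \cite{Dad} that a countable amenable group with $H^2(G;\Q)\neq0$ is not operator norm stable. There is an exact sequence
\[
0\to H^1(N;\Q)_\theta\to H^2(G;\Q)\to H^2(N;\Q)^\theta\to0.
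\]
The left-hand term is nonzero if $1$ is an eigenvalue. The right-hand term is nonzero if $d=2$ and $\det\theta=1$. The only remaining case is that $d=2$ and the eigenvalues are $-1$ and $\lambda=p/q$, where $p,q$ are coprime nonzero integers and $|p|\neq|q|$.

In this case let $N_\lambda=\{a\in N\mid q\theta a=pa\}$. It is a finitely generated torsion-free module of rank one over $\Z[\lambda,\lambda^{-1}]=\Z[1/pq]$, so it is generated by a single element $b$. The quotient $N/N_\lambda$ is infinite cyclic, and $\theta$ acts on it by $-1$. The number $p^2+q^2$ is at least $5$ and is not divisible by $4$, so it has an odd prime factor $\ell$. Then $\lambda^2\equiv-1$ modulo $\ell$. Hence $\lambda$ has order four modulo $\ell$, and $\lambda+1$ is invertible modulo $\ell$. It follows that
\[
\overline N=N/\ell N_\lambda\cong\Z\oplus\Z/\ell,\qquad\text{with $\theta$ acting as }(-1,\lambda).
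\]

Put $\overline G=\overline N\rtimes\Z$. The dual of $\overline N$ contains a clopen invariant union of four circles, which are permuted cyclically and fixed pointwise by $\alpha^4$. So $C^*(\overline G)$ has a direct summand isomorphic to $M_4(C(\T^2))$. Every finite dimensional representation annihilates the Bott class of this summand. Voiculescu's unitaries \cite{Voi,EL} give a unital $*$-homomorphism $\varphi:C^*(\overline G)\to\cQ$ that does not annihilate it. Thus $\varphi$ is not liftable.

Suppose that $G$ is stable. Then the composition of $\varphi$ with the quotient map lifts to representations $\pi_n$ of $G$. Let $a=\ell b$, and let $t$ be the generator of $\Z$. Since $\pi_n(a)\to1$, we can write $\pi_n(a)=\exp(ih_n)$ with $h_n$ self-adjoint and $\|h_n\|\to0$. Taking logarithms in the relation $\pi_n(t)\pi_n(a)^q\pi_n(t)^*=\pi_n(a)^p$ gives
\[
q\,\pi_n(t)h_n\pi_n(t)^*=p\,h_n
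\]
for large $n$. Comparing norms, we find $h_n=0$. As $a$ normally generates $\ell N_\lambda$, the representations $\pi_n$ factor through $\overline G$ for large $n$ and lift $\varphi$. This is a contradiction.
\end{proof}

In particular, the fundamental group $\Z^2\rtimes_A\Z$ of a torus bundle over the circle is operator norm stable if and only if $\det A=-1$ and $\operatorname{tr}A\neq0$. The simplest example is $A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Its subgroup $\Z^2\rtimes_{A^2}\Z$ of index two is not stable, but by Corollary~\ref{hyperbolic}(ii) a single integer decides which of its approximate representations are close to true ones. The groups in the last part of the proof have no rational cohomology in positive even degrees, so cohomology alone does not determine the list in Corollary~\ref{classification}.

Theorem~\ref{main} also applies to systems that are not algebraic. An expansive homeomorphism has finitely many points of each period. If it has the shadowing property, it has periodic shadowing, because the orbit that shadows a cycle is unique. So $C(X)\rtimes_\alpha\Z$ is matricially stable for every such system with $\dim X\leq1$, and in particular for every subshift of finite type.

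Our argument does not give an explicit dependence of $\delta$ on $\epsilon$, and it does not reach dimension three. The second restriction enters in Lemma~\ref{position}, where orbits could meet the boundary three times. More seriously, it enters in Theorem~\ref{lift}, which fails already for the three-dimensional cube \cite{ES}. For a hyperbolic automorphism of $\T^3$, one would have to show that approximate invariance excludes the local obstructions to lifting $C(\T^3)$. We do not know whether it does.

\end{document}
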